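\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}

\title[P\'olya's conjecture at high frequency]{Sabine Averaging and P\'olya's Conjecture at High Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's conjecture for large eigenvalues of the Laplacian, with no assumption on periodic billiard trajectories. Our main application is to convex planar domains: there is an absolute constant $j_0$ such that the $j$th Dirichlet eigenvalue of every such domain satisfies P\'olya's inequality for all $j\ge j_0$. In any dimension, the Dirichlet inequality holds on a convex domain once the frequency times the inradius exceeds a dimensional constant. It has at most finitely many exceptions on each $C^{1,1}$ domain, and so does the Neumann inequality on each smooth domain. The proof averages over chord lengths, in a way that resembles the quantum Sabine law, to show that periodic trajectories can cancel at most two thirds of the boundary term in Weyl's law.
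\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns P\'olya's conjecture at high frequency. Let $\Omega\Subset\R^d$, $d\ge2$, be open with boundary $\Gamma$, and let $0<\lambda_1^2\le\lambda_2^2\le\dots$ be its Dirichlet eigenvalues. Put
$$\cN(\lambda):=\#\{j:\lambda_j\le\lambda\},\qquad L_d:=(2\pi)^{-d}\omega_d,$$
where $\omega_d$ is the volume of the unit ball. P\'olya \cite{Po1} conjectured that
\begin{equation}\label{polya}
\cN(\lambda)\le L_d|\Omega|\lambda^d,
\end{equation}
and that the reverse inequality holds for the Neumann problem. Inequality \eqref{polya} is known for tiling domains \cite{Po2}, for balls \cite{FLPS}, and for certain products \cite{La,HW}. For general domains it is known up to a constant factor \cite{Be,LY}, and for Lipschitz domains up to a factor $1+\e$ above an explicit frequency \cite{JL}. See \cite{Kr,Fi} for the Neumann problem, and \cite{FL1,FL2} for versions averaged in $\lambda$.

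The usual route to \eqref{polya} for large $\lambda$ is the formula
\begin{equation}\label{twoterm}
\cN(\lambda)=L_d|\Omega|\lambda^d-\tfrac14L_{d-1}|\Gamma|\lambda^{d-1}+o(\lambda^{d-1})
\end{equation}
of Ivrii and Melrose \cite{Iv,Me}. It requires that the periodic billiard trajectories have measure zero. Whether this always holds is a long-standing open problem, even for smooth convex planar domains. Moreover, \eqref{twoterm} concerns one domain at a time. We remove the dynamical hypothesis from the high frequency P\'olya inequality, and make the inequality uniform over convex domains.

To see why periodic trajectories should be harmless, we give a heuristic that resembles Galkowski's quantum Sabine law \cite{Ga}. There, the decay rate in a leaky cavity is found by averaging the effect of one reflection along a trajectory and dividing by the average chord length. Consider a closed trajectory with $N$ chords of average length $l_N$ and reflection coefficients $R_1,\dots,R_N$. Heuristically, it carries a mode of frequency $\lambda$ when
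$$e^{i\lambda Nl_N}R_1\cdots R_N=1,$$
up to a Maslov factor. Taking moduli gives Sabine's law. In our setting $|R_i|=1$, and we take arguments instead. The allowed frequencies then form a progression of step $2\pi/(Nl_N)$. A family of such trajectories can therefore raise $\cN$ above its mean by $\pi/(Nl_N)$, in units of $(2\pi)^{-d}\lambda^{d-1}$ times its phase space volume. The boundary term in \eqref{twoterm} is also a Sabine quotient. In the same units, it lowers the mean by $\pi/2$ per reflection, that is, by $\pi/(2l_N)$. The net effect is at most
\begin{equation}\label{heur}
\frac{\pi}{l_N}\Big(\frac1N-\frac12\Big).
\end{equation}
In Euclidean space $N\ge2$, and $N=2$ forces normal incidence, which has measure zero. So \eqref{heur} is negative almost everywhere, whatever the dynamics. (On the two-dimensional hemisphere $N=2$ almost everywhere, and \eqref{polya} is an equality infinitely often; see \cite{FMS}.)

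We first state three consequences of our main estimate, Theorem \ref{t:general}.

\subsection{Convex domains in the plane}
For $d=2$, inequality \eqref{polya} reads $\lambda_j^2\ge4\pi j/|\Omega|$.

\begin{theorem}\label{t:plane}
There is an absolute constant $j_0$ such that, for every bounded convex open set $\Omega\subset\R^2$,
$$\lambda_j^2>\frac{4\pi j}{|\Omega|}\qquad\text{for all }j\ge j_0.$$
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item Nothing is assumed about the smoothness or the eccentricity of $\Omega$. The Dirichlet conjecture for convex planar domains is thus reduced to finitely many indices $j$.
\item We do not prove the conjecture for $j<j_0$. The proof uses compactness and gives no numerical value for $j_0$.
\end{itemize}
\end{remarks}

\subsection{Convex domains in all dimensions}
Let $r_\Omega$ denote the inradius of $\Omega$.

\begin{theorem}\label{t:convex}
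For $d\ge2$ and $\e>0$ there is $\Lambda=\Lambda(d,\e)$ such that, for every bounded convex open set $\Omega\subset\R^d$ and every $\lambda\ge\Lambda/r_\Omega$,
$$\cN(\lambda)\le L_d|\Omega|\lambda^d-\Big(\frac1{12}-\e\Big)L_{d-1}|\Gamma|\lambda^{d-1}.$$
\end{theorem}

The closest uniform results known to us are those of Frank and Larson \cite{FL1,FL2}. They concern the Riesz means $\sum_j(\lambda^2-\lambda_j^2)_+^s$ with $s>0$, in which periodic trajectories do not affect the second term. Theorems \ref{t:plane} and \ref{t:convex} concern $s=0$.

\subsection{Nonconvex domains}
We call a Lipschitz domain \emph{semiconvex} if it is locally the epigraph of a semiconvex function (see Section \ref{s:semiconvex}). Convex domains and $C^{1,1}$ domains are semiconvex. Let $\cN_{\rm Neu}$ be the Neumann counting function.

\begin{theorem}\label{t:nonconvex}
If $\Omega\Subset\R^d$ is semiconvex, then
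$$\limsup_{\lambda\to\infty}\frac{\cN(\lambda)-L_d|\Omega|\lambda^d}{\lambda^{d-1}}\le-\frac1{12}L_{d-1}|\Gamma|.$$
If $\Gamma$ is $C^\infty$, then also
$$\liminf_{\lambda\to\infty}\frac{\cN_{\rm Neu}(\lambda)-L_d|\Omega|\lambda^d}{\lambda^{d-1}}\ge\frac1{12}L_{d-1}|\Gamma|.$$
In particular, the corresponding P\'olya inequalities fail for at most finitely many eigenvalues.
\end{theorem}

\begin{remarks}\leavevmode
\begin{itemize}
\item For $C^\infty$ boundaries, both statements follow by combining Lemma \ref{l:sabine} with a formula of Safarov \cite{Sa,SV}. We have not seen this consequence recorded. It is our only proof of the Neumann statement.
\item For $C^\infty$ boundaries, trajectories with $N=3$ have measure zero \cite{Ry,Vo}. The same proof then gives $1/8$ in place of $1/12$.
\end{itemize}
\end{remarks}

\subsection{The general setup}
Let $u_j$ be real orthonormal Dirichlet eigenfunctions, extended by zero, and let
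$$e(x,\lambda):=\sum_{\lambda_j\le\lambda}u_j(x)^2.$$
Let $dz=dx\,d\xi$ be Liouville measure on $S^*\Omega=\Omega\times S^{d-1}$, and let $d\sigma$ be surface measure on $\Gamma$. Let $T(z)\in(0,\infty]$ be the minimal period of the billiard trajectory through $z$. To obtain uniform statements we let the domain vary with the frequency. The convergence of domains used here is local, and is defined in Section \ref{s:semiconvex}.

\begin{theorem}\label{t:general}
Let $\Omega_n$ be bounded semiconvex domains with spectral functions $e_n$. Suppose that $\Omega_n\to\Omega$, where $\Omega$ may be unbounded, and that $\lambda^{(n)}\to\infty$. Then for $0\le\chi\in C_c^\infty(\R^d)$, writing $\lambda=\lambda^{(n)}$,
\begin{multline*}
\limsup_{n\to\infty}\lambda^{1-d}\int_{\Omega_n}\chi(x)\big(e_n(x,\lambda)-L_d\lambda^d\big)dx\\
\le-\frac{L_{d-1}}4\int_\Gamma\chi\,d\sigma+\frac{\pi}{(2\pi)^d}\int_{S^*\Omega}\frac{\chi(x)}{T(z)}\,dz.
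\end{multline*}
\end{theorem}

For a fixed smooth domain and $\chi=1$ on $\overline\Omega$, this is contained in Safarov's formula. His proof uses a parametrix for the wave group, which is not available at our regularity.

\subsection{Outline of the Proof}
We split the spectral function into the contributions of short and long times in the wave group. Transversal reflections are handled by following chords. The rest of the boundary analysis rests on identities obtained by integration by parts.

The basic input is a pointwise bound on spectral clusters up to the boundary. We obtain it from a Morawetz multiplier, in the manner of Perthame and Vega \cite{PV}.

Times comparable to the wavelength produce the boundary term. The remaining short times are decomposed dyadically; compare Seeley \cite{Se}. At time scale $t$ the contribution is controlled by the oscillation of the normal on balls of radius $t$, and these oscillations are summable. The proof uses commutator identities of the type found in Harrell and Stubbe \cite{HS}.

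For long times we use semiclassical measures, as G\'erard and Leichtnam did for $C^{1,1}$ domains \cite{GL}. We derive the law of reflection by commuting with translations by a few wavelengths. It follows that, above a point $z$, the limiting distribution of frequencies looks uniform when tested with times less than $T(z)$. Beurling's extremal function then bounds the error by $\pi/T(z)$. Averaging over chords gives \eqref{heur}.

\subsection{Organization of the paper}
Sections \ref{s:prelim} and \ref{s:billiard} collect preliminaries and prove the averaging lemma. Section \ref{s:cluster} bounds spectral clusters. Section \ref{s:short} treats short times, and Section \ref{s:long} treats long times and proves Theorem \ref{t:general}. Theorems \ref{t:nonconvex}, \ref{t:convex} and \ref{t:plane} are deduced in Sections \ref{s:app1}, \ref{s:app2} and \ref{s:app3}.

\section{Preliminaries}\label{s:prelim}

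\subsection{Notation}
We write $H=-\Delta$ with Dirichlet conditions, $h=\lambda^{-1}$, and $\la s\ra=(1+s^2)^{1/2}$. A bound containing $\la s\ra^{-\infty}$ holds with every negative power. The Fourier transform is normalized by $f(s)=\int\hat f(t)e^{-its}dt$. We write $\Op_h$ for semiclassical quantization, and refer to \cite{Zw} for its calculus and for semiclassical measures.

The heat kernel of $H$ is bounded by the free one. In particular, for every $\Omega$,
\begin{equation}\label{heat}
e(x,\lambda)\le C_d\lambda^d.
\end{equation}
We use finite speed of propagation in the following form. Let $f\in\mathcal S(\R)$ be even, with $\supp\hat f\subset[-t,t]$. Then the kernel $f(\sqrt H)(x,y)$ vanishes for $|x-y|>t$, and equals the free kernel $f(|D|)(x,y)$ when $x\in\Omega$ and $\dist(x,\Gamma)>t$.

\subsection{Semiconvex domains}\label{s:semiconvex}
Let $M\ge1$. We say that $\Omega$ is \emph{$M$-semiconvex in $U$} if each point of $\Gamma\cap U$ is the origin of Euclidean coordinates in which
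$$\Omega\cap B(0,1/M)=\{x_d>\gamma(x')\}\cap B(0,1/M),$$
where $\gamma$ is $M$-Lipschitz and $\gamma+M|x'|^2$ is convex. This property is preserved under magnification. We call $\Omega$ \emph{semiconvex} if this holds with $U=\R^d$ for some $M$. A convex set containing $B(y,\eta)$ is $M$-semiconvex in $B(y,R)$, with $M$ depending only on $d,R,\eta$. The outward normal $\nu$ is defined wherever $\gamma$ is differentiable.

Except in limits of sequences, $\Omega$ will be bounded and semiconvex. Our constants, however, depend only on the value of $M$ in the indicated ball.

Semiconvex domains satisfy a uniform exterior ball condition. Hence $u_j\in H^2(\Omega)$ \cite{Ad}. The exterior ball barrier and interior estimates also give, for $u\in H^1_0(\Omega)$ and $h\le1$,
\begin{equation}\label{grad}
|\nabla u(x)|\le C\sup_{B(x,h)\cap\Omega}\big(h^{-1}|u|+h|\Delta u|\big)
\end{equation}
if $\Omega$ is $M$-semiconvex in $B(x,1)$.

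Let $\osc(p,t)$ be the oscillation of $\nu$ on $\Gamma\cap B(p,t)$.

\begin{lemma}\label{l:osc}
If $\Omega$ is $M$-semiconvex in $B(0,R+1)$, then for $t>0$
$$\int_{\Gamma\cap B(0,R)}\osc(p,t)\,d\sigma(p)\le Ct.$$
\end{lemma}

\begin{proof}
We may take $t$ small and work in one chart, with the convex function $\tilde\gamma=\gamma+M|x'|^2$. For any affine function $\alpha$, the supremum of $|\nabla(\tilde\gamma-\alpha)|$ on $B(x',t)$ is at most $C/t$ times the mean of $|\tilde\gamma-\alpha|$ on $B(x',2t)$ \cite[Section 6.3]{EG}. By Poincar\'e's inequality, the oscillation of $\nabla\tilde\gamma$ on $B(x',t)$ is therefore at most $Ct^{2-d}|D^2\tilde\gamma|(B(x',2t))$. The measure $|D^2\tilde\gamma|\le C\Delta\tilde\gamma$ has locally bounded mass. Now integrate in $x'$.
\end{proof}

We write $\Omega_n\to\Omega$ if each point of $\R^d$ has a neighborhood in which, for large $n$, one of the following holds. Either $\Omega_n$ and $\Omega$ are all empty, or they are all full, or in common coordinates they are the epigraphs of $\gamma_n$ and $\gamma$, where $\gamma_n\to\gamma$ uniformly with bounded Lipschitz and semiconvexity constants. By Blaschke's selection theorem, convex sets containing a common ball have a convergent subsequence.

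If $\gamma$ is differentiable at $x'$ and $x_n'\to x'$, then $\nabla\gamma_n(x_n')\to\nabla\gamma(x')$ whenever the left side is defined \cite[Theorem 24.5]{Ro}. This has three consequences. The normal $\nu$ is continuous wherever it is defined. The surface measures $d\sigma_n$ converge weakly to $d\sigma$. Finally, for almost every $x'$ and any $h_n\to0$,
\begin{equation}\label{blowup}
h_n^{-1}\big(\Omega_n-(x',\gamma_n(x'))\big)\longrightarrow\{y:y\cdot\nu<0\},
\end{equation}
where $\nu$ is the normal at $(x',\gamma(x'))$ and the graphs converge locally uniformly.

\subsection{The Rellich identity}
Let $u\in H^2\cap H^1_0$ be real and $f=(\Delta+\lambda^2)u$. For a smooth function $a$ and a smooth vector field $Z$, integration by parts gives
\begin{equation}\label{cacc}
\int_\Omega a\,(|\nabla u|^2-\lambda^2u^2)=\int_\Omega\tfrac12(\Delta a)u^2-a\,uf
\end{equation}
and, using \eqref{cacc} with $a=\dv Z$,
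\begin{multline}\label{rellich}
\int_\Gamma(Z\cdot\nu)|\partial_\nu u|^2=\int_\Omega2\sum_{a,b}\partial_aZ_b\,\partial_au\,\partial_bu-\tfrac12(\Delta\dv Z)u^2\\
+\int_\Omega f\,\big(2Z\cdot\nabla u+u\dv Z\big).
\end{multline}

\section{The billiard ball flow and map}\label{s:billiard}

In this section $\Omega$ is locally semiconvex and may be unbounded. Let $\mathcal B$ be the set of inward unit vectors $q=(p,\xi)$ at points of $\Gamma$, with the measure $dq=|\xi\cdot\nu|\,d\sigma\,d\xi$. The fiber of $\mathcal B$ over $p$ has mass $\omega_{d-1}$. Let $l(q)$ be the length of the chord starting at $q$.

By the area formula, almost every line meets $\Gamma$ in a locally finite set, transversally and at points where $\nu$ exists. Also,
\begin{equation}\label{santalo}
dz=dq\,dr\qquad\text{for }z=(p+r\xi,\xi),\quad0<r<l(q).
\end{equation}
So the billiard ball map $\beta$ is defined almost everywhere on $\{l<\infty\}$ and preserves $dq$. By Poincar\'e recurrence, the orbits which stay in a given ball and have $\sum_kl(\beta^kq)<\infty$ form a null set.

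Call $z\in S^*\Omega$ \emph{regular} if its trajectory has finitely many reflections in each bounded time interval, all transversal and at points where $\nu$ exists. Almost every $z$ is regular, and the billiard flow $\varphi_t$ on regular points preserves $dz$.

\begin{lemma}\label{l:return}
Let $z_0$ be regular and $0<t_1\le t_2<T(z_0)$. Then $z_0$ has a neighborhood $W$ such that $\varphi_t(z)\notin W$ for all regular $z\in W$ and $t_1\le|t|\le t_2$.
\end{lemma}

\begin{proof}
Otherwise there are regular $z_k\to z_0$ and $t_k\to t$, with $t_1\le|t|\le t_2$, such that $\varphi_{t_k}(z_k)\to z_0$. The reflections of $z_0$ are transversal, and $\nu$ is continuous at the reflection points. By induction on the number of reflections, the successive chords of $z_k$ converge to those of $z_0$. Since $z_0$ lies over the interior of $\Omega$, the time $t$ is not a reflection time. Hence $\varphi_t(z_0)=z_0$, which contradicts $|t|<T(z_0)$.
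\end{proof}

The next lemma is the rigorous form of \eqref{heur}. As in \cite{Ga}, let
$$l_N(q):=\frac1N\sum_{k=0}^{N-1}l(\beta^kq)$$
be the average chord length.

\begin{lemma}\label{l:sabine}
Let $0\le\chi\in C_c(\R^d)$ and $T_0>0$, and put $\chi^{T_0}(p):=\sup_{B(p,T_0)}\chi$. Then
$$\frac{\pi}{(2\pi)^d}\int_{S^*\Omega}\frac{\chi}{T}\,dz\le\frac{L_{d-1}}6\int_\Gamma\chi^{T_0}d\sigma+\frac{C_d}{T_0}\int_\Omega\chi\,dx.$$
In particular, if $\Omega$ is bounded, then $\pi(2\pi)^{-d}\int dz/T\le\frac16L_{d-1}|\Gamma|$.
\end{lemma}

\begin{proof}
The set $\{T>T_0\}$ gives the last term. Let $\mathcal B_N$ be the set of $q$ with minimal period $N$ under $\beta$ and with $T=Nl_N\le T_0$. The set $\mathcal B_1$ is empty. An orbit in $\mathcal B_2$ retraces its chord, so $\xi=-\nu$ and $\mathcal B_2$ is null.

Let $\chi^*(q)$ be the supremum of $\chi$ on the trajectory of $q$. The functions $\chi^*$ and $l_N$ are $\beta$-invariant on $\mathcal B_N$. By \eqref{santalo} and the invariance of $dq$,
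$$\int_{\{T\le T_0\}}\frac\chi T\,dz\le\sum_{N\ge3}\int_{\mathcal B_N}\frac{\chi^*\,l}{Nl_N}\,dq=\sum_{N\ge3}\int_{\mathcal B_N}\frac{\chi^*}{N}\,dq\le\frac{\omega_{d-1}}3\int_\Gamma\chi^{T_0}d\sigma.$$
Since $\pi(2\pi)^{-d}\omega_{d-1}=L_{d-1}/2$, the first claim follows. For the second, take $0\le\chi\le1$ with $\chi=1$ on $\overline\Omega$ and let $T_0\to\infty$.
\end{proof}

\section{Spectral clusters up to the boundary}\label{s:cluster}

\begin{lemma}\label{l:cluster}
Let $\Omega$ be $M$-semiconvex in $B(x_0,4)$ and let $\lambda\ge1$. If $u$ is a linear combination of the $u_j$ with $|\lambda_j-\lambda|\le1$, then
\begin{gather}
\|\partial_\nu u\|_{L^2(\Gamma\cap B(x_0,1))}\le C\lambda\|u\|_{L^2},\label{trace}\\
\sup_{B(x_0,1)}\big(|u|+h|\nabla u|\big)\le C\lambda^{(d-1)/2}\|u\|_{L^2}.\label{sup}
\end{gather}
\end{lemma}

By duality, \eqref{sup} gives
\begin{equation}\label{sum}
\sum_{|\lambda_j-\lambda|\le1}u_j(x)^2+h^2|\nabla u_j(x)|^2\le C\lambda^{d-1},\qquad x\in B(x_0,1).
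\end{equation}
The same bound holds for the normal derivatives, almost everywhere on $\Gamma\cap B(x_0,1)$.

\begin{proof}
We may assume that $u$ is real and $\|u\|=1$. Then $\|\nabla u\|\le2\lambda$, and $f=(\Delta+\lambda^2)u$ has $\|f\|\le3\lambda$. Fix $x\in B(x_0,2)$ and write $B_s=B(x,s)$. Summing cut-off vertical fields over charts, we find $Z$ with bounded derivatives, $Z\cdot\nu\ge0$ on $\Gamma$, and $Z\cdot\nu\ge1$ on $\Gamma\cap B_1$. Then \eqref{rellich} gives $\|\partial_\nu u\|_{L^2(\Gamma\cap B_1)}\le C\lambda$. This proves \eqref{trace}.

Next let $A\ge1$ be large, and put
$$K:=\sup_{s\ge Ah}\ \frac1s\int_{B_s}u^2.$$
Let $Ah\le r\le1/4$ and $\psi(y)=(r^2+|y-x|^2)^{1/2}$. We apply \eqref{rellich} to $Z=\zeta\nabla\psi$, where $0\le\zeta\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. We have $\operatorname{Hess}\psi\ge r^2\psi^{-3}$ and
$$|Z|\le C,\qquad|\dv Z|\le C\psi^{-1},\qquad|\Delta\dv Z|\le C\psi^{-3}.$$
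A dyadic decomposition gives $\int\psi^{-m}u^2\le CKr^{1-m}$ for $m=2,3$. Therefore
$$\frac1r\int_{B_{2r}}|\nabla u|^2\le C\big(\lambda^2+Kr^{-2}+\lambda(K/r)^{1/2}\big)\le C\lambda^2(1+KA^{-2}).$$
Now use \eqref{cacc} with a cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$. This gives
$$\frac{\lambda^2}r\int_{B_r}u^2\le\frac1r\int_{B_{2r}}|\nabla u|^2+CKr^{-2}+C\lambda(K/r)^{1/2}\le C\lambda^2(1+KA^{-2}).$$
For $r>1/4$ we have $r^{-1}\int_{B_r}u^2\le4$. Hence $K\le C+CKA^{-2}$, and $K\le C$ once $A$ is large. Thus $\int_{B_s}u^2\le Cs$ for all $s\ge h$.

The function $v=e^{h^2H}u$ lies in the same cluster and has bounded norm, so it satisfies the same estimate. By the Gaussian bound for the heat kernel,
$$|u(x)|\le Ch^{-d}\int e^{-|x-y|^2/4h^2}|v(y)|\,dy\le Ch^{(1-d)/2}.$$
This applies to $h^2Hu$ as well, and \eqref{grad} completes the proof.
\end{proof}

\section{Analysis of short times near the boundary}\label{s:short}

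Fix an even real $\rho\in\mathcal S(\R)$ with $\int\rho=1$, such that $\hat\rho$ is supported in $[-1,1]$ and constant on $[-1/2,1/2]$. Let $\vartheta(s):=\int_s^\infty\rho$, and put
$$\Theta_t(\mu):=\vartheta(t(\mu-\lambda))-\vartheta(t(\mu+\lambda)).$$
This is an even smoothing of $1_{[-\lambda,\lambda]}$, with Fourier transform supported in $[-t,t]$. For $\chi\in C_c^\infty(\R^d)$ define
$$\cR_t:=\int_\Omega\chi(x)\big(\Theta_t(\sqrt H)(x,x)-\Theta_t(|D|)(x,x)\big)dx,$$
and let $g_t(s):=1_{(-\infty,0]}(s)-\vartheta(ts)$. The function $g_t$ is upper semicontinuous and rapidly decreasing, and $\int g_t=0$.

The moments of $\rho$ of positive order vanish. So for fixed $t$ and $\lambda\ge1$ we have $\Theta_t(|D|)(x,x)=L_d\lambda^d+O(1)$, and
\begin{equation}\label{split}
\int_\Omega\chi\,(e(x,\lambda)-L_d\lambda^d)\,dx=\cR_t+\sum_jg_t(\lambda_j-\lambda)\int\chi u_j^2+O_t(1).
\end{equation}
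This section estimates $\cR_t$.

\subsection{A single time scale}
For $1\le\alpha\le2$ let $\psi(s):=\vartheta(s)-\vartheta(s/\alpha)$. This is an odd Schwartz function, and $\hat\psi$ is supported in $\{1/4\le|t|\le1\}$. For $k\ge1$ put
$$F(\mu):=\psi(\mu-k)+\psi(-\mu-k).$$
With $k=\lambda t$ we have $\Theta_t(\mu)-\Theta_{t/\alpha}(\mu)=F(t\mu)$. All moments of $\psi$ vanish. Hence the free kernel of $F(|D|)$ and its derivatives are $O(k^{-\infty})$ on the diagonal.

\begin{lemma}\label{l:dyadic}
Let $0\in\Gamma$, let $\Omega$ be $M$-semiconvex in $B(0,20)$, and put $\e=\osc(0,10)$. Then, uniformly for $1\le\alpha\le2$ and for $\chi$ in a bounded subset of $C_c^\infty(B(0,2))$,
$$\Big|\int_\Omega\chi(x)F(\sqrt H)(x,x)\,dx\Big|\le C(\e+k^{-1})k^{d-1}.$$
\end{lemma}

\begin{proof}
By \eqref{sum} the left side is $O(k^{d-1})$, so we may assume that $\e$ is small. Choose coordinates in which $|\nu+e_d|\le\e$ on $\Gamma\cap B(0,10)$. In this ball $1_\Omega$ is nondecreasing along every unit vector $v$ with $v_d>\e$. So $\Omega$ is an epigraph there, and $|x_d|\le C\e$ on $\Gamma\cap B(0,10)$. Put
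$$S_{ab}(x):=\sum_jF(\lambda_j)\,\partial_au_j(x)\,\partial_bu_j(x).$$

\emph{Step 1: tangential derivatives.} We claim that for $a<d$, any $b$, and $\theta$ in a bounded subset of $C_c^\infty(B(0,5))$,
\begin{equation}\label{tang}
\Big|\int\theta S_{ab}\Big|\le C(\e+k^{-1})k^{d+1}.
\end{equation}
Write $E_j=\lambda_j^2$, and define
\begin{align*}
X_{j\ell}&=\int x_au_ju_\ell,&P_{j\ell}&=\int u_j\,\partial_au_\ell,\\
Y_{j\ell}&=\int_\Gamma\nu_a\,\partial_\nu u_j\,\partial_\nu u_\ell\,d\sigma,&Q_{j\ell}&=\int\theta u_j\,\partial_bu_\ell.
\end{align*}
Green's formula gives
\begin{equation}\label{comm}
(E_j-E_\ell)X_{j\ell}=-2P_{j\ell},\qquad(E_j-E_\ell)P_{j\ell}=-Y_{j\ell}.
\end{equation}

Let $\Psi(\mu)=\int_{-\infty}^\mu2s\,\psi(s-k)\,ds$, and define $\Phi(\mu^2)=\Psi(\mu)+\Psi(-\mu)$. Then $\Phi'(\mu^2)=F(\mu)$. Since $\hat\psi$ vanishes near $0$, we have $\Phi(\mu^2)=\int c(t)\cos(t\mu)\,dt$ with $c$ smooth and supported in $[-1,1]$. Also,
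\begin{equation}\label{Phi}
|\Phi^{(m)}(\mu^2)|\le Ck^{1-m}\la\mu-k\ra^{-\infty},\qquad\mu\ge0,\quad m=0,1,2.
\end{equation}
Introduce the divided difference
$$D_{j\ell}:=\frac{\Phi(E_j)-\Phi(E_\ell)-\Phi'(E_\ell)(E_j-E_\ell)}{(E_j-E_\ell)^2},$$
extended by continuity to $E_j=E_\ell$. By \eqref{comm},
$$\big(\Phi(E_\ell)-\Phi(E_j)\big)X_{j\ell}-2F(\lambda_\ell)P_{j\ell}=-2D_{j\ell}Y_{j\ell}.$$
Multiply by $Q_{j\ell}$ and sum. Parseval's identity gives
$$\sum_jX_{j\ell}Q_{j\ell}=\int\theta x_au_\ell\,\partial_bu_\ell,\qquad\sum_\ell X_{j\ell}Q_{j\ell}=\int\theta u_j\,\partial_b(x_au_j),$$
and $\sum_jP_{j\ell}Q_{j\ell}=\int\theta\,\partial_au_\ell\,\partial_bu_\ell$. Therefore
\begin{equation}\label{sumrule}
\int\theta S_{ab}=-\frac{\delta_{ab}}2\sum_j\Phi(E_j)\int\theta u_j^2+\sum_{j,\ell}D_{j\ell}Y_{j\ell}Q_{j\ell}.
\end{equation}
The first term on the right is $O(k^d)$, by \eqref{sum} and \eqref{Phi}.

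Split $Y=Y'+Y''$, where $Y'$ is the integral over $\Gamma\cap B(0,10)$. On this set $|\nu_a|\le\e$. For integers $m,n\ge1$, let $\|\cdot\|_{mn}$ be the Hilbert--Schmidt norm of the block $\lambda_j\in[m-1,m)$, $\lambda_\ell\in[n-1,n)$. We use \eqref{trace} on one factor of $Y'$ and \eqref{sum} on the other, and we use \eqref{sum} for $Q$. This gives
\begin{gather*}
\|Y'\|_{mn}\le C\e\,mn\min(m,n)^{\frac{d-1}2},\\
\sum_m\|Q\|_{mn}^2\le Cn^{d+1},\qquad\|Q\|_{mn}\le Cn\,m^{\frac{d-1}2}.
\end{gather*}
If $|m-n|\ge2$, then $|E_j-E_\ell|\ge\frac14(m+n)|m-n|$ on the block. If $|m-n|\le1$ we use Taylor's formula instead. In both cases \eqref{Phi} yields
$$|D_{j\ell}|\le\frac{C\la n-k\ra^{-\infty}}{(m+n)\la m-n\ra}+\frac{Cm\la m-k\ra^{-\infty}}{(m+n)^2\la m-n\ra^2}.$$
Consequently $\sum|D_{j\ell}Y'_{j\ell}Q_{j\ell}|$ is at most
$$C\e\sum_n\la n-k\ra^{-\infty}n^{\frac{d+1}2}\sum_m\frac{\|Q\|_{mn}}{\la m-n\ra}+C\e\sum_m\la m-k\ra^{-\infty}\sum_n\frac{m^{d+1}}{\la m-n\ra^2},$$
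which is $O(\e k^{d+1})$ by the Cauchy--Schwarz inequality.

The same bounds, with constants depending on all of $\Omega$, show that the sum with $Y''$ converges absolutely. We claim that it vanishes. Taking Laplace transforms in $t$, one checks that
$$2D_{j\ell}=\int c(t)\int_0^ts\,\frac{\sin((t-s)\lambda_j)}{\lambda_j}\,\frac{\sin(s\lambda_\ell)}{\lambda_\ell}\,ds\,dt.$$
Insert the factor $\rho(\eta\lambda_j)\rho(\eta\lambda_\ell)/\rho(0)^2$, where $0<\eta<1$; we may assume that $\rho$ was chosen with $\rho(0)\neq0$. The sum over $j$ now produces the normal derivative of the kernel of $\rho(\eta\sqrt H)\sin((t-s)\sqrt H)/\sqrt H$, evaluated between $\supp\theta$ and $\Gamma\setminus B(0,10)$. This is zero by finite speed of propagation. Letting $\eta\to0$ proves the claim, and with it \eqref{tang}.

\emph{Step 2: the normal derivative.} Let $\kappa\in C_c^\infty(-4,4)$ equal $1$ on $[-3,3]$, and put
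$$\zeta(x)=\kappa(x_d)\int_0^{x_d}\chi(x',s)\,ds.$$
Apply \eqref{rellich} with $Z=\zeta e_d$ to each $u_j$, multiply by $F(\lambda_j)$, and sum:
\begin{multline*}
2\int\partial_d\zeta\,S_{dd}=\int_\Gamma\zeta\nu_d\sum_jF(\lambda_j)|\partial_\nu u_j|^2\\
-2\sum_{a<d}\int\partial_a\zeta\,S_{ad}+\frac12\int(\Delta\partial_d\zeta)F(\sqrt H)(x,x).
\end{multline*}
On $\Gamma$ we have $|\zeta|\le C\e$. So by \eqref{sum} and \eqref{tang}, the right side is $O((\e+k^{-1})k^{d+1})$. In $\Omega$, the function $\partial_d\zeta-\chi$ is supported at distance greater than $1$ from $\Gamma$. There $S_{dd}$ equals its free value, which is $O(k^{-\infty})$. Thus $\int\chi S_{dd}$ also satisfies the bound \eqref{tang}.

Finally, \eqref{cacc} and \eqref{sum} give
$$\sum_{a=1}^d\int\chi S_{aa}=k^2\int\chi F(\sqrt H)(x,x)+O(k^d),$$
and the lemma follows.
\end{proof}

\subsection{Summation over scales}

\begin{lemma}\label{l:short}
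Let $\Omega$ be $M$-semiconvex in $B(0,R+30)$, and let $\chi$ lie in a bounded subset of $C_c^\infty(B(0,R))$. Then
\begin{equation}\label{tele}
|\cR_{t_2}-\cR_{t_1}|\le C\lambda^{d-1}\Big(t_2+\frac1{\lambda t_1}\Big),\qquad h\le t_1\le t_2\le1.
\end{equation}
Moreover, for all $\lambda>0$,
\begin{equation}\label{crude}
\Big|\int_\Omega\chi\,(e(x,\lambda)-L_d\lambda^d)\,dx\Big|\le C\lambda^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h\le t\le1$ and $1\le\alpha\le2$. Decompose $\chi$ by a partition of unity with bounded overlap into pieces of diameter at most $t$. Pieces at distance greater than $t$ from $\Gamma$ do not contribute to $\cR_t-\cR_{t/\alpha}$. Each other piece lies in a ball $B(p_i,2t)$ with $p_i\in\Gamma$. After magnifying by $1/t$, Lemma \ref{l:dyadic} bounds its contribution by
$$C(\lambda t)^{d-1}\Big(\osc(p_i,10t)+\frac1{\lambda t}\Big)\le C\lambda^{d-1}\int_{\Gamma\cap B(p_i,t)}\Big(\osc(p,11t)+\frac1{\lambda t}\Big)d\sigma(p).$$
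By Lemma \ref{l:osc}, we get $|\cR_t-\cR_{t/\alpha}|\le C\lambda^{d-1}(t+1/(\lambda t))$. Summing over dyadic scales gives \eqref{tele}.

For $\lambda\le1$, \eqref{crude} follows from \eqref{heat}. Let $\lambda\ge1$. The integrand of $\cR_h$ is $O(\lambda^d)$ by \eqref{heat}, and is supported within distance $h$ of $\Gamma$. So $\cR_h=O(\lambda^{d-1})$, and $\cR_1=O(\lambda^{d-1})$ by \eqref{tele}. Now use \eqref{split} with $t=1$, together with \eqref{sum}.
\end{proof}

\begin{lemma}\label{l:boundary}
In the setting of Theorem \ref{t:general}, form $\cR_t$ from $\Omega_n$ and $\lambda=\lambda^{(n)}$. Then for $0<\tau\le1$,
$$\limsup_{n\to\infty}\Big|\lambda^{1-d}\cR_\tau+\frac{L_{d-1}}4\int_\Gamma\chi\,d\sigma\Big|\le C\tau.$$
\end{lemma}

\begin{proof}
Fix $A\ge1$. Then $\Theta_{Ah}(\mu)=f_A(h\mu)$, where $f_A=1_{[-1,1]}*A\rho(A\,\cdot)$ does not depend on $n$. The integrand of $\cR_{Ah}$ is supported within distance $Ah$ of $\Gamma_n$. We may therefore work in one chart and write $x=(x',\gamma_n(x')+hs)$ with $0<s\le CA$.

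For almost every $x'$, the magnified domains converge to a half-space by \eqref{blowup}. Their heat kernels then converge pointwise, for every time, as one sees from the Brownian bridge representation. These kernels are the Laplace transforms of the spectral measures at $x$, and the spectral measures obey \eqref{heat}. Hence $h^df_A(h\sqrt H)(x,x)$ converges to the corresponding half-space kernel.

Let $K_A(x-y)$ be the free kernel of $f_A(|D|)$. By the method of images, at distance $r$ from the boundary of a half-space the diagonal kernel is $K_A(0)-K_A(2re_d)$. Here $r=s(1+|\nabla\gamma|^2)^{-1/2}$. Dominated convergence gives
$$\lambda^{1-d}\cR_{Ah}\to-\int_\Gamma\chi\,d\sigma\int_0^\infty K_A(2re_d)\,dr=-\frac14\int_\Gamma\chi\,d\sigma\int_{\R^{d-1}}\frac{f_A(|\xi'|)}{(2\pi)^{d-1}}\,d\xi'.$$
The last integral tends to $L_{d-1}$ as $A\to\infty$. Apply \eqref{tele} with $t_1=Ah$ and $t_2=\tau$, and let $A\to\infty$.
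\end{proof}

\section{Microlocal analysis of long times}\label{s:long}

We now work in the setting of Theorem \ref{t:general}. We omit the index $n$ from $H$, $u_j$, $\lambda_j$ and $h$, and pass to subsequences freely. Let $U(t)=e^{-it\sqrt H}$.

\subsection{The limiting distribution of frequencies}
By \eqref{sum}, along a subsequence there is a positive measure $\fm$ on $S^*\Omega\times\R$ such that
\begin{equation}\label{defm}
\int a(z)g(s)\,d\fm=\lim h^{d-1}\sum_jg(\lambda_j-\lambda)\la\Op_h(a)u_j,u_j\ra
\end{equation}
for $a\in C_c^\infty(\Omega\times\R^d)$ and continuous, rapidly decreasing $g$. The bound \eqref{sum} also prevents mass from escaping to $\Gamma$ or to $|\xi|=\infty$. So \eqref{defm} holds for $a=\chi(x)$ too. Over a bounded part of $\Omega$, the mass of $\fm$ on unit intervals in $s$ is uniformly bounded.

Suppose that $G\in\mathcal S$, that $\supp\hat G\subset[-\delta,\delta]$, and that $a$ is supported at distance greater than $\delta$ from $\Gamma$. The function $G(\mu-\lambda)$ differs negligibly, for $\mu\ge0$, from the even function $G(\mu-\lambda)+G(-\mu-\lambda)$. By finite speed of propagation we may thus replace $\sqrt H$ by $|D|$ in \eqref{defm}. Computing the trace gives
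\begin{equation}\label{weyl}
\int a\,G\,d\fm=(2\pi)^{-d}\int_{S^*\Omega}a\,dz\int_\R G\,ds.
\end{equation}
Taking $G\ge0$ shows that $\fm$ is absolutely continuous in $z$. So $d\fm=d\fm_z(s)\,dz$, where $\int\la s\ra^{-2}d\fm_z$ is locally integrable in $z$. Our aim is to extend \eqref{weyl} to times up to $T(z)$.

\subsection{The law of reflection}
A family $K$ of Hilbert--Schmidt operators has semiclassical measure $\mu$ if $\tr(K^*\Op_h(a)K)\to\int a\,d\mu$ for $a\in C_c^\infty(\R^{2d})$. This is the usual semiclassical measure of the $\ell^2$-valued function $(Ke_i)_i$, where $(e_i)$ is an orthonormal basis.

\begin{lemma}\label{l:reflect}
Let $g\in\mathcal S$ and $K=h^{(d-1)/2}g(\sqrt H-\lambda)A$, where $A$ is uniformly bounded on $L^2$ and has range supported in a fixed compact subset of $\Omega$. Along a subsequence, $U(t)K$ has a semiclassical measure $\mu_t$ for every $t$. These measures are absolutely continuous with respect to $dz$, and $\mu_t=(\varphi_t)_*\mu_0$.
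\end{lemma}

\begin{proof}
Let $w(t)=e^{it\lambda}(U(t)Ke_i)_i$, extended by zero outside $\Omega_n$. Decomposing $g$ over unit intervals and using Lemma \ref{l:cluster}, we get
\begin{equation}\label{wbound}
|w|+h|\nabla w|+|\partial_tw|+|\partial_t^2w|\le C,
\end{equation}
locally uniformly in $x$ and uniformly in $t$. With $P=-h^2\Delta-1$, the wave equation becomes
$$2ih\,\partial_tw=Pw-h^2(\partial_\nu w)\,d\sigma_n+h^2\partial_t^2w\qquad\text{in }\R\times\R^d.$$

Fix $\chi\in C_c^\infty(\R^d)$ and $y\in\R^d$, and let $Bw(x)=\chi(x)w(x-hy)$. This operator has symbol $b=\chi(x)e^{-iy\cdot\xi}$. Commuting $B$ with $P$ and using \eqref{wbound}, we obtain
\begin{equation}\label{evol}
\frac d{dt}\la Bw,w\ra=\big\la\nabla\chi\cdot(hDw)(\cdot-hy),w\big\ra+\mathcal E+O(h),
\end{equation}
where $|\mathcal E|\le C\int_{\Gamma_n}(|Bw|+|B^*w|)\,d\sigma_n$. Now $w$ vanishes on $\Gamma_n$ and is locally Lipschitz with constant $C/h$. So $|w(x\pm hy)|\le Ch^{-1}\dist(x\pm hy,\Gamma_n)$. By \eqref{blowup} and dominated convergence,
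\begin{equation}\label{error}
\limsup_{n\to\infty}\,\sup_t|\mathcal E|\le C\int_\Gamma|\chi|\,|y\cdot\nu|\,d\sigma.
\end{equation}

By \eqref{evol} the functions $\la Bw,w\ra$ are equicontinuous in $t$. So along a subsequence $\mu_t$ exists for all $t$ and is weakly continuous. It is carried by $\overline\Omega\times S^{d-1}$. By \eqref{wbound} its projection to $x$ has locally bounded density, so it does not charge $\Gamma$. Moreover,
$$U(t)KK^*U(-t)\le Ch^{d-1}|g|^2(\sqrt H-\lambda).$$
Hence $\mu_t=f(t,z)\,dz$, with $f(t,z)\le C\int|g|^2d\fm_z$ for all $t$.

For $\phi\in C_c^\infty(\R)$, \eqref{evol} and \eqref{error} give
\begin{equation}\label{weak}
\Big|\iint(\partial_t+\xi\cdot\nabla_x)(\phi b)\,f\,dz\,dt\Big|\le C_\phi\int_\Gamma|\chi|\,|y\cdot\nu|\,d\sigma.
\end{equation}
Take first $\chi\in C_c^\infty(\Omega)$. The exponentials $e^{-iy\cdot\xi}$ span a dense subspace of $C(S^{d-1})$, so $(\partial_t+\xi\cdot\nabla_x)f=0$ in the interior. Thus $f$ is constant along almost every space-time chord, and has boundary values at its ends.

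These boundary values are locally integrable for $|\xi\cdot\nu|\,d\xi\,d\sigma\,dt$. Indeed, by \eqref{santalo}, the integral over the ends of chords longer than $r$ is at most $r^{-1}$ times the mass of $f$ within distance $r$ of $\Gamma$. By \eqref{wbound} this is locally bounded, uniformly in $r$.

Integrating along chords, we can now rewrite \eqref{weak} as
$$\Big|\int_\Gamma\chi(x)\,\Xi_x(y)\,d\sigma\Big|\le C_\phi\int_\Gamma|\chi|\,|y\cdot\nu|\,d\sigma,$$
where
$$\Xi_x(y):=\iint e^{-iy\cdot\xi}\phi(t)f(t,x,\xi)\,(\xi\cdot\nu)\,d\xi\,dt.$$
Since $\chi$ is arbitrary, $|\Xi_x(y)|\le C_\phi|y\cdot\nu(x)|$ for almost every $x\in\Gamma$ and all rational $y$. By continuity in $y$, this holds for all $y$. In particular $\Xi_x$ vanishes on the tangent plane at $x$. By Fourier inversion in that plane, the measure $\big(\int\phi f\,dt\big)(\xi\cdot\nu)\,d\xi$ projects to zero on it. This says that, almost everywhere, $f(t,x,\xi)$ is unchanged when $\xi$ is reflected.

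So $f$ is constant along almost every billiard trajectory. For each $r$, this gives $\mu_{t+r}=(\varphi_r)_*\mu_t$ for almost every $t$. Weak continuity and the uniform bound on $f$ extend the equality to all $t$.
\end{proof}

\subsection{Times shorter than the period}

\begin{lemma}\label{l:uniform}
Let $G$ be continuous, with $G=O(\la s\ra^{-2})$ and $\supp\hat G\subset[-T_0,T_0]$. Then for almost every $z$ with $T(z)>T_0$,
$$\int G\,d\fm_z=(2\pi)^{-d}\int G\,ds.$$
\end{lemma}

\begin{proof}
Let $z_0=(x_0,\xi_0)$ be regular with $T(z_0)>T_0$, and fix $T_1\in(T_0,T(z_0))$. It suffices to find a neighborhood $W'$ of $z_0$ such that \eqref{weyl} holds for this $G$ and for $|a|^2$ in place of $a$, for all $a\in C_c^\infty(W')$. Countably many such neighborhoods then cover the regular points with $T>T_0$.

Let $\phi\in\mathcal S$ have $\phi(0)=1$ and $\hat\phi\in C_c^\infty$. Replacing $G$ by $G\phi(\eta\,\cdot)$ and letting $\eta\to0$, we may assume that $G\in\mathcal S$ and $\supp\hat G\subset(-T_1,T_1)$.

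Let $\delta=\min(T_1,\dist(x_0,\Gamma))$. By Lemma \ref{l:return} there is a neighborhood $W$ of $z_0$, lying over $B(x_0,\delta/4)$, with
$$\varphi_t(W)\cap W=\emptyset\qquad\text{for }\delta/4\le|t|\le T_1,$$
up to null sets. Choose a neighborhood $W'$ of $z_0$ and $0<r<\delta/4$ such that $V:=\bigcup_{|t|\le r}\varphi_t(\overline{W'})$ is a compact subset of $W$.

Apply a partition of unity to $\hat G$. The part supported in $|t|\le\delta/2$ is covered by \eqref{weyl}. Every other part has integral zero, and has the form $e^{-it_0s}g_1(s)$ with $\delta/4\le|t_0|\le T_1$ and $\supp\hat g_1\subset[-r,r]$. Put $g_2=\phi(\eta\,\cdot)$, with $\eta$ so small that $\supp\hat g_2\subset[-r,r]$. Since we may let $\eta\to0$ afterwards, it is enough to prove
\begin{equation}\label{goal}
\int|a|^2e^{-it_0s}g_1\bar g_2\,d\fm=0.
\end{equation}

Extend $a$ homogeneously in $\xi$ and cut it off near $|\xi|=1$. Let $A$ be a quantization of $a$ with kernel compactly supported in $\Omega\times\Omega$, and put
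$$K_i=h^{(d-1)/2}g_i(\sqrt H-\lambda)A^*,\qquad i=1,2.$$
By \eqref{sum}, $\|K_i\|_{\HS}$ is bounded. The left side of \eqref{goal} is the limit of $e^{it_0\lambda}\tr(K_2^*U(t_0)K_1)$.

Let $c\in C_c^\infty(W)$ equal $1$ near $V$, and extend it in the same way with a wider cutoff in $|\xi|$. As in \eqref{weyl}, we may replace $\sqrt H$ by $|D|$ in $K_i$. Egorov's theorem for $e^{-it|D|}$, $|t|\le r$, then gives $\|(1-\Op_h(c))K_i\|_{\HS}\to0$. In particular, the measure $\mu_0$ of $K_1$ is carried by $W$. By Lemma \ref{l:reflect}, $\mu_{t_0}(W)=0$. Hence
$$|\tr(K_2^*U(t_0)K_1)|\le\|K_2\|_{\HS}\,\|\Op_h(c)^*U(t_0)K_1\|_{\HS}+o(1)\to0,$$
which proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{t:general}}
We use Beurling's extremal function \cite{Va}. For every $T_0>0$ there is a continuous $M_{T_0}\ge1_{(-\infty,0]}$, with Fourier transform supported in $[-T_0,T_0]$, such that
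$$M_{T_0}-1_{(-\infty,0]}=O(\la s\ra^{-2}),\qquad\int\big(M_{T_0}-1_{(-\infty,0]}\big)\,ds=\frac\pi{T_0}.$$

Pass to a subsequence which realizes the upper limit in the theorem, and along which $\fm$ exists. Fix $0<\tau\le1$. The function $g_\tau$ is upper semicontinuous and $\chi\ge0$. So by \eqref{split}, Lemma \ref{l:boundary} and \eqref{defm}, this upper limit is at most
\begin{equation}\label{almost}
-\frac{L_{d-1}}4\int_\Gamma\chi\,d\sigma+C\tau+\int_{S^*\Omega}\chi(x)\int g_\tau\,d\fm_z\,dz.
\end{equation}

For rational $T_0\ge\tau$, the function $G=M_{T_0}-\vartheta(\tau\,\cdot)$ majorizes $g_\tau$. It satisfies the hypotheses of Lemma \ref{l:uniform}, and $\int G=\pi/T_0$. Letting $T_0$ increase to $T(z)$, we get
$$\int g_\tau\,d\fm_z\le\frac\pi{(2\pi)^d\,T(z)}\qquad\text{for almost every $z$ with }T(z)>\tau.$$

For the remaining $z$, fix $G_0$ with $\la s\ra^{-2}\le G_0\le C\la s\ra^{-2}$ and $\supp\hat G_0\subset[-1,1]$. A multiple of the convolution of $\la s\ra^{-2}$ with a suitable nonnegative Schwartz function will do. For $T_0\le\tau$ we have $|g_\tau(s)|\le CG_0(T_0s)$. So Lemma \ref{l:uniform} gives $\int g_\tau\,d\fm_z\le C/T(z)$ for almost every $z$ with $T(z)\le\tau$.

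By Lemma \ref{l:sabine}, $\chi/T$ is integrable. Hence $\int_{\{T\le\tau\}}\chi/T\,dz\to0$ as $\tau\to0$. Letting $\tau\to0$ in \eqref{almost} proves the theorem.\qed

\section{Application to nonconvex domains}\label{s:app1}

Apply Theorem \ref{t:general} with $\Omega_n=\Omega$, with any sequence $\lambda^{(n)}\to\infty$, and with $\chi=1$ on $\overline\Omega$. By Lemma \ref{l:sabine} the right side is at most
$$\Big(-\frac14+\frac16\Big)L_{d-1}|\Gamma|=-\frac1{12}L_{d-1}|\Gamma|.$$
This is the Dirichlet part of Theorem \ref{t:nonconvex}.

For the Neumann part we use Safarov's formula \cite{Sa}, \cite[Section 1.7]{SV}. Let $\Gamma$ be $C^\infty$. The formula requires that the billiard flow be defined almost everywhere, which we saw in Section \ref{s:billiard}. It places
$$\lambda^{1-d}\big(\cN_{\rm Neu}(\lambda)-L_d|\Omega|\lambda^d\big)-\tfrac14L_{d-1}|\Gamma|$$
between $Q(\lambda-o(1))-o(1)$ and $Q(\lambda+o(1))+o(1)$, where
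$$Q(\lambda)=(2\pi)^{-d}\int_{\{T<\infty\}}\frac{\{\pi-\mathbf q(z)-\lambda T(z)\}_{2\pi}}{T(z)}\,dz.$$
Here $\mathbf q$ is a real phase shift, and $\{\cdot\}_{2\pi}$ is the residue modulo $2\pi$ in $[-\pi,\pi)$. Lemma \ref{l:sabine} gives $|Q|\le\frac16L_{d-1}|\Gamma|$. This completes the proof of Theorem \ref{t:nonconvex}.\qed

\section{Application to convex domains}\label{s:app2}

We prove Theorem \ref{t:convex}. By scaling, assume that $r_\Omega=1$ and $B(0,1)\subset\Omega$. In this section $C$ depends only on $d$. The diameter of $\Omega$ is not bounded, and $\Omega$ may have very sharp edges. We therefore treat its thin and thick parts separately.

\subsection{The local width}
Let $\delta(x)=\dist(x,\R^d\setminus\Omega)$, and define
$$w(x):=\max_{y\in\overline\Omega}\big(\delta(y)-\tfrac14|x-y|\big).$$
Then $w$ is $\frac14$-Lipschitz, and $\delta\le w\le1$ on $\Omega$. For $x\in\Omega$, the set $\Omega$ contains a ball of radius $w(x)$ centered within $4w(x)$ of $x$. To see this, take a maximizing $y$ and, if $|x-y|>4w(x)$, shrink $B(y,\delta(y))$ towards $x$ by the factor $4w(x)/|x-y|$.

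The first estimate below follows from the rolling lemma of Sch\"utt and Werner \cite{SW}, whose short proof we include.

\begin{lemma}\label{l:width}
We have $|\Omega|\le|\Gamma|$ and, for $0<\eta<1/2$,
$$\sigma(\Gamma\cap\{w\le\eta\})\le C\eta|\Gamma|,\qquad\int_{\Omega\cap\{w\le\eta\}}\frac{dx}w\le C\eta|\Gamma|.$$
\end{lemma}

\begin{proof}
For $p\in\Gamma$, let $r(p)$ be the radius of the largest ball in $\Omega$ touching $\Gamma$ at $p$. Let $0<s<1$. The convex set $\{\delta\ge s\}$ contains $(1-s)\Omega$, so its boundary has area at least $(1-s)^{d-1}|\Gamma|$. The nearest point projection onto this set is $1$-Lipschitz. It maps $\{r\ge s\}\subset\Gamma$ onto $\{\delta=s\}$. Hence
$$\sigma(\{r<s\})\le(d-1)s|\Gamma|.$$
Let $p(x)$ be a point of $\Gamma$ nearest to $x$. The same projections and the coarea formula give
$$\int_\Omega\phi(p(x))\,dx\le\int_\Gamma\phi(p)\,r(p)\,d\sigma$$
for measurable $\phi\ge0$. Taking $\phi=1$ gives $|\Omega|\le|\Gamma|$. Each $x\in\overline\Omega$ lies in the largest closed ball touching at $p(x)$, so $w(x)\ge\frac34r(p(x))$. Both remaining estimates follow, the second by taking $\phi=r^{-1}1_{\{0<r\le4\eta/3\}}$.
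\end{proof}

Fix a small $\eta>0$ and $R\ge T_0\ge1$. Let $\chi_Q(x)=\chi_0(x/R-Q)$, $Q\in\mathbb Z^d$, be a smooth nonnegative partition of unity with compact supports. Call $Q$ \emph{thick} if $\supp\chi_Q$ contains a point of $\Omega$ where $w\ge\eta$. Let $\chi_{\rm thin}$ be the sum of the other $\chi_Q$. Write
$$I(\chi):=\lambda^{1-d}\int_\Omega\chi\,(e(x,\lambda)-L_d\lambda^d)\,dx.$$

\subsection{The thin part}
Choose a maximal family of disjoint balls $B(x_i,w_i/10)$, where $x_i\in\Omega$ and $w_i=w(x_i)$. Since $w$ is $\frac14$-Lipschitz, the balls $B(x_i,w_i/2)$ cover $\Omega$, and the balls $B_i=B(x_i,w_i)$ have bounded overlap. So there are $\zeta_i\in C_c^\infty(B_i)$ with $\sum\zeta_i=1$ on $\Omega$ and $|\partial^\alpha\zeta_i|\le C_\alpha w_i^{-|\alpha|}$.

The set $(\Omega-x_i)/w_i$ is convex and contains a unit ball centered in $\overline{B(0,4)}$. It is therefore $M$-semiconvex in $B(0,31)$ with $M=M(d)$. Also, $|B_i\cap\Omega|\ge w_i^d/C$. Applying \eqref{crude} to this set at frequency $\lambda w_i$ gives
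$$|I(\chi_{\rm thin}\zeta_i)|\le Cw_i^{d-1}\le C\int_{B_i\cap\Omega}\frac{dx}w.$$
Only balls on which $w\le2\eta$ contribute. By Lemma \ref{l:width},
\begin{equation}\label{thin}
|I(\chi_{\rm thin})|+\int_\Gamma\chi_{\rm thin}\,d\sigma\le C\eta|\Gamma|.
\end{equation}

\subsection{The thick part}
Let $\e'>0$. We claim that there is $\Lambda=\Lambda(d,\eta,R,T_0,\e')$ such that, for $\lambda\ge\Lambda$ and every thick $Q$,
\begin{equation}\label{thick}
I(\chi_Q)\le L_{d-1}\int_\Gamma\Big(\frac{\chi_Q^{T_0}}6-\frac{\chi_Q}4\Big)d\sigma+\frac C{T_0}\int_\Omega\chi_Q\,dx+\e',
\end{equation}
where $C$ is the constant of Lemma \ref{l:sabine}.

Suppose not. After translating to $Q=0$, we obtain bounded convex sets $\Omega_n$ and frequencies $\lambda^{(n)}\to\infty$ which violate \eqref{thick}. Each $\Omega_n$ contains a ball of radius $\eta$ centered in $B(0,CR)$. So a subsequence converges to a convex domain, possibly unbounded. The right side of \eqref{thick} converges to the corresponding expression for the limit. Theorem \ref{t:general} and Lemma \ref{l:sabine} now give a contradiction.

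Each thick $Q$ has a ball of radius $\eta$ in $\Omega$ within distance $CR$ of $RQ$. So there are at most $C\eta^{-d}|\Omega|$ thick $Q$. Also, $\sum_Q\chi_Q^{T_0}\le1+CT_0/R$. We sum \eqref{thick}, add \eqref{thin}, and use $|\Omega|\le|\Gamma|$. For $\lambda\ge\Lambda$ this gives
$$\frac{\cN(\lambda)-L_d|\Omega|\lambda^d}{|\Gamma|\lambda^{d-1}}\le-\frac{L_{d-1}}{12}+C\Big(\eta+\frac1{T_0}+\frac{T_0}R+\frac{\e'}{\eta^d}\Big).$$
Choose $\eta$ small and $T_0$ large, then $R$ large, and then $\e'$ small. This proves Theorem \ref{t:convex}.\qed

\section{Application to planar convex domains}\label{s:app3}

Let $\Lambda=\Lambda(2,1/24)$ be given by Theorem \ref{t:convex}. That theorem gives $\cN(\lambda)<|\Omega|\lambda^2/4\pi$ when $\lambda r_\Omega\ge\Lambda$. It remains to treat domains that are only a bounded number of wavelengths wide. A division into such collapsing and noncollapsing regimes is also used in \cite{FL2}.

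\begin{lemma}\label{l:collapse}
There are constants $c_1,C_1>0$, depending only on $\Lambda$, such that for every bounded convex $\Omega\subset\R^2$ and every $\lambda\le\Lambda/r_\Omega$,
$$\cN(\lambda)\le(1-c_1)\frac{|\Omega|\lambda^2}{4\pi}+C_1.$$
\end{lemma}

\begin{proof}
Take a diameter of $\Omega$, of length $L$, as the horizontal axis. Let $b\le L$ be the vertical extent of $\Omega$. Then
$$\tfrac12Lb\le|\Omega|\le r_\Omega|\Gamma|\le4Lr_\Omega,$$
so $\lambda b\le8\Lambda$.

Cut $\Omega$ by vertical lines into $J$ pieces of length $L/J$. Enclose the $i$th piece in the smallest rectangle with horizontal and vertical sides, and let $b_i\le b$ be its height. The upper and lower boundaries of $\Omega$ each have total variation at most $2b$. Hence
$$\frac LJ\sum_ib_i\le|\Omega|+\frac{4Lb}J\le\Big(1+\frac8J\Big)|\Omega|.$$
By the min-max principle, $\cN(\lambda)$ is at most the sum of the counting functions of these rectangles, with Neumann conditions on the vertical sides and Dirichlet conditions on the horizontal ones. With $s_i=\lambda b_i/\pi$, the $i$th of these is at most
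$$s_i+\frac{L\lambda}{\pi J}\sum_{m\ge1}\Big(1-\frac{m^2}{s_i^2}\Big)_+^{1/2}.$$
The sum $\sum_{m\ge1}(1-m^2/s^2)_+^{1/2}$ is continuous in $s$ and vanishes for $s\le1$. It is strictly less than the corresponding integral, which is $\pi s/4$. So there is $c_0\in(0,1)$ such that the sum is at most $(1-c_0)\pi s/4$ for all $s\le8\Lambda/\pi$. Therefore
$$\cN(\lambda)\le\frac{8\Lambda J}\pi+(1-c_0)\Big(1+\frac8J\Big)\frac{|\Omega|\lambda^2}{4\pi}.$$
Fix $J\ge16/c_0$ and take $c_1=c_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}]
Let $j>j_0:=C_1/c_1$, and suppose that $|\Omega|\lambda_j^2\le4\pi j$. We have $j\le\cN(\lambda_j)$. If $\lambda_jr_\Omega\ge\Lambda$, Theorem \ref{t:convex} gives $j<|\Omega|\lambda_j^2/4\pi\le j$, which is impossible. If $\lambda_jr_\Omega<\Lambda$, Lemma \ref{l:collapse} gives $j\le(1-c_1)j+C_1<j$, which is also impossible. Increasing $j_0$ by $1$ gives the statement.
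\end{proof}

\appendix
\section{List of notation}
\begin{itemize}
\item[-] $\cN$, $L_d$, $e(x,\lambda)$, $r_\Omega$: counting function, Weyl constant, spectral function, inradius -- Section 1
\item[-] $M$-semiconvex, $\osc(p,t)$, $\Omega_n\to\Omega$ -- Section \ref{s:semiconvex}
\item[-] $\varphi_t$, $\beta$, $l_N$, $T(z)$: billiard flow and map, average chord length, minimal period -- Section \ref{s:billiard}
\item[-] $\Theta_t$, $g_t$, $\cR_t$: smoothed cutoff, its error, short time remainder -- Section \ref{s:short}
\item[-] $\fm$, $\fm_z$: limiting distribution of frequencies -- \eqref{defm}
\item[-] $w(x)$: local width -- Section \ref{s:app2}
\end{itemize}

\begin{thebibliography}{FLPS}
\bibitem[Ad]{Ad} V. Adolfsson, \emph{$L^2$-integrability of second order derivatives for Poisson's equation in nonsmooth domains}, Math. Scand. 70 (1992).
\bibitem[Be]{Be} F. A. Berezin, \emph{Covariant and contravariant symbols of operators}, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).
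\bibitem[EG]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem[Fi]{Fi} N. Filonov, \emph{On the P\'olya conjecture for the Neumann problem in planar convex domains}, Comm. Pure Appl. Math. (2025).
\bibitem[FLPS]{FLPS} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, \emph{P\'olya's conjecture for Euclidean balls}, Invent. Math. 234 (2023).
\bibitem[FL1]{FL1} R. L. Frank and S. Larson, \emph{Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains}, Invent. Math. (2025).
\bibitem[FL2]{FL2} R. L. Frank and S. Larson, \emph{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, preprint, 2024.
\bibitem[FMS]{FMS} P. Freitas, J. Mao and I. Salavessa, \emph{P\'olya-type inequalities on spheres and hemispheres}, Ann. Inst. Fourier (2025).
\bibitem[Ga]{Ga} J. Galkowski, \emph{The quantum Sabine law for resonances in transmission problems}, arXiv:1511.05091.
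\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).
\bibitem[HS]{HS} E. M. Harrell and J. Stubbe, \emph{On trace identities and universal eigenvalue estimates for some partial differential operators}, Trans. Amer. Math. Soc. 349 (1997).
\bibitem[HW]{HW} X. He and Z. Wang, \emph{P\'olya's conjecture for thin products}, preprint, 2024.
\bibitem[Iv]{Iv} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980).
\bibitem[JL]{JL} R. Jiang and F. Lin, \emph{P\'olya's conjecture up to $\e$-loss and quantitative estimates for the remainder of Weyl's law}, preprint, 2025.
\bibitem[Kr]{Kr} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992).
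\bibitem[La]{La} A. Laptev, \emph{Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces}, J. Funct. Anal. 151 (1997).
\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the Schr\"odinger equation and the eigenvalue problem}, Comm. Math. Phys. 88 (1983).
\bibitem[Me]{Me} R. B. Melrose, \emph{Weyl's conjecture for manifolds with concave boundary}, Proc. Sympos. Pure Math. 36 (1980).
\bibitem[PV]{PV} B. Perthame and L. Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. 164 (1999).
\bibitem[Po1]{Po1} G. P\'olya, \emph{Mathematics and plausible reasoning}, Princeton University Press, 1954.
\bibitem[Po2]{Po2} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. 11 (1961).
\bibitem[Ro]{Ro} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.
\bibitem[Ry]{Ry} M. Rychlik, \emph{Periodic points of the billiard ball map in a convex domain}, J. Differential Geom. 30 (1989).
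\bibitem[Sa]{Sa} Yu. Safarov, \emph{Exact asymptotics of the spectrum of a boundary value problem, and periodic billiards}, Math. USSR-Izv. 33 (1989).
\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of eigenvalues of partial differential operators}, Amer. Math. Soc., 1997.
\bibitem[SW]{SW} C. Sch\"utt and E. Werner, \emph{The convex floating body}, Math. Scand. 66 (1990).
\bibitem[Se]{Se} R. Seeley, \emph{A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of $\R^3$}, Adv. Math. 29 (1978).
\bibitem[Va]{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. 12 (1985).
\bibitem[Vo]{Vo} Ya. B. Vorobets, \emph{On the measure of the set of periodic points of a billiard}, Math. Notes 55 (1994).
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

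\end{document}
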